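\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\Ea}{E_{\al}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Which harmonic maps are limits of $\al$-harmonic maps?]{Which harmonic maps between two-spheres are limits of $\al$-harmonic maps?}
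\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study limits of $\al$-harmonic maps from a Riemannian two-sphere to the round two-sphere, at every level of energy. A nonconstant limit, together with its concentration points, is a critical point of an explicit renormalised energy on a finite-dimensional space of rational maps, and the total degree of the bubbles at each point is at least the local degree of the limit there. Conversely, every nondegenerate critical point satisfying this inequality is a limit. For a generic metric on the domain this characterises the nonconstant limits completely. We also obtain matching rules and exact scales for the bubbles, and a formula for the Morse index. On the round sphere, a nontrivial dilation is never even a weak limit.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a smooth Riemannian metric on $S^2$, and let $u$ map $(S^2,g)$ to the unit sphere $S^2\subset\R^3$. We write $e(u)=\frac12|\nabla u|^2$ and $E(u)=\int e(u)\,dA$. The $\al$-harmonic maps of Sacks and Uhlenbeck \cite{SU} are the critical points of
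\[
\Ea(u)=\frac12\int_{S^2}(2+|\nabla u|^2)^\al\,dA,\qquad \al>1 .
\]
If $\al_n\downarrow1$ and the maps $u_n$ are $\al_n$-harmonic with $E_{\al_n}(u_n)$ bounded then, along a subsequence,
\begin{equation}\label{limit}
u_n\rightharpoonup u\ \text{ in }W^{1,2},\qquad e(u_n)\,dA\rightharpoonup e(u)\,dA+\nu .
\end{equation}
The measure $\nu$ is supported at the finitely many points where bubbles form. The map $u$ is harmonic, hence holomorphic or antiholomorphic \cite[(11.5)]{EL}. We call a pair $(u,\nu)$ that arises in this way a \emph{limit}.

Lamm, Malchiodi and Micallef \cite{LMM1} asked which harmonic maps this process captures, with the aim of attaching a Morse index to a harmonic map with bubbles. For round $g$ and $\al$ close to $1$, they showed that $\al$-harmonic maps of degree one and nearly minimal energy are rotations. In \cite{LMM2} they raised the threshold to Dirichlet energy $12\pi$. Similar low-energy theorems hold for other approximations \cite{HLM,Gi}. Sharp \cite{Sh} found the position and scale of a single bubble of degree one on surfaces of positive genus. Gao and Zhu \cite{GZ} proved rigidity for $\al$-harmonic diffeomorphisms of the round sphere, and for maps of small Morse index into $S^m$, $m\geqslant3$. In these results the limit has degree at most one in absolute value, and the hypotheses leave little room for bubbling. Here we allow any degree and any number of bubbles.

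If a nonconstant harmonic map $u$ has local degree $k$ at $p$, set
\[
A(u,p)=\lim_{x\to p}\frac{|u(x)-u(p)|^2}{\dist(x,p)^{2k}} .
\]
For $k=1$ this is $e(u)(p)$. Fix a nonzero degree, and positive integers $k_j$ (the \emph{orders}) and $d_j$ (the \emph{weights}) for $1\leqslant j\leqslant \ell$, where $\ell\geqslant0$. Let $\cM$ be the manifold of pairs $(u,p)$, where $u$ is harmonic of that degree, the points $p_1,\dots,p_\ell$ are distinct, and $u$ has local degree $k_j$ at $p_j$. The \emph{renormalised energy} is the function on $\cM$ given by
\begin{equation}\label{W}
W(u,p)=\int_{S^2}(1+e(u))\log(1+e(u))\,dA+4\pi\sum_j\frac{d_j}{k_j}\log A(u,p_j).
\end{equation}
It is invariant under isometries of the domain and rotations of the target. We call a critical point \emph{nondegenerate} if the kernel of its Hessian is tangent to its orbit under these symmetries.

\begin{theorem}\label{t:main}
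Let $u\colon(S^2,g)\to S^2$ be a nonconstant harmonic map.
\begin{enumerate}
\item[(a)] If $(u,\nu)$ is a limit, then $\nu=4\pi\sum_jd_j\delta_{p_j}$, where the integer $d_j$ is at least the local degree $k_j$ of $u$ at $p_j$, and $(u,p)$ is a critical point of $W$.
\item[(b)] Conversely, let $d_j\geqslant k_j$ and let $(u,p)$ be a nondegenerate critical point of $W$. Then for all $\al$ close to $1$ there are $\al$-harmonic maps $u_\al$, with bounded $\al$-energy, which converge to $(u,4\pi\sum_j d_j\delta_{p_j})$ as in \eqref{limit}. If every $k_j$ is $1$, they can be chosen with Morse index
\[
\ind u_\al=\ind_{(u,p)}W+\sum_j(3d_j-2).
\]
\item[(c)] For a residual set of metrics in each conformal class, all critical points of all the functions $W$ are nondegenerate. For these metrics the condition in \textup{(a)} is necessary and sufficient, and there are only countably many limits with $u$ nonconstant, up to rotations of the target.
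\end{enumerate}
\end{theorem}

In particular, a bubble forms either at a branch point of $u$ or at a critical point of $e(u)$. It was shown in \cite{LMM1} that nontrivial dilations are not strong limits. In fact no amount of bubbling makes them weak limits.

\begin{corollary}\label{c:round}
If $g$ is round and $(u,\nu)$ is a limit with $\deg u=\pm1$, then $u$ is an isometry.
\end{corollary}

The bubbles obey a similar rule. Consider harmonic maps $\om\colon\C\cup\{\infty\}\to S^2$ of fixed nonzero degree, with local degree $k$ at $\infty$, and with marked points $p_j\in\C$ of orders $k_j$ and weights $d_j$. Their \emph{total weight} is $d=|\deg\om|+\sum_jd_j$. Using the flat metric on $\C$, set $A(\om,\infty)=\lim_{z\to\infty}|z|^{2k}|\om(z)-\om(\infty)|^2$ and
\begin{equation}\label{Wflat}
W^\flat(\om,p)=\int_\C e(\om)\log e(\om)\,dA+4\pi\frac dk\log A(\om,\infty)+4\pi\sum_j\frac{d_j}{k_j}\log A(\om,p_j).
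\end{equation}

\begin{theorem}\label{t:tree}
Let $u_n$ be as above, converging to a bubble tree as in Section~\ref{s:tree}.
\begin{enumerate}
\item[(i)] Every nonconstant bubble, marked with the points where further energy concentrates, is a critical point of $W^\flat$.
\item[(ii)] If a neck encloses energy $4\pi d$ and meets a nonconstant component at a point of local degree $k$, then $d\geqslant k$.
\item[(iii)] If this neck joins two nonconstant components, then one is holomorphic, the other is antiholomorphic, and both have local degree $k$ there. If $A,A'$ are their coefficients at the two ends of the neck, the ratio $\delta_n$ of their scales satisfies
\[
\lim_{n\to\infty}\frac{\delta_n^{\,k}}{\al_n-1}=\frac{2d}{k^2\sqrt{AA'}} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part \textup{(a)} of Theorem~\ref{t:main} holds for every metric. For special metrics, including the round one, we do not decide which degenerate critical points are limits. Nor do we prove a converse when $u$ is constant.
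\end{remark}

The role of $W$ is modelled on that of the renormalised energy of Bethuel, Brezis and H\'elein \cite{BBH}, and the matching of local degrees in (iii) recalls the admissible covers of Harris and Mumford \cite{HM}. We rely on the energy identity of Li and Zhu \cite{LZ}. Hopf differential identities for $\al$-harmonic maps were used in \cite{La,LW}, and balancing against conformal vector fields in \cite{LMM1,GZ}. The interaction of holomorphic and antiholomorphic components was studied, for almost harmonic maps, by Topping \cite{To}. Our existence proof follows the finite-dimensional reduction method of \cite{AM}.

The argument is organised as follows. Section~\ref{s:prelim} fixes notation. In Section~\ref{s:hopf} we show that the Hopf differential has size exactly $\al-1$, and deduce that each component is critical. The Hopf differential does not vanish in the necks, so each neck carries a winding number. In Section~\ref{s:neck} these numbers give the remaining necessary conditions. In Section~\ref{s:glue} we glue trees of critical points and compute their index. Theorem~\ref{t:main} is proved in Section~\ref{s:pf}, and the round sphere is treated in Section~\ref{s:round}. The Appendix supplies a tree of bubbles for every pair $d\geqslant k$.

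\section{Rational maps and bubble trees}\label{s:prelim}

\subsection{Stereographic coordinates}
Put $\ep=\al-1$, $e=e(u)$ and $\rho=(1+e)^\ep$. The $\al$-harmonic maps are the critical points of $\cF(u)=\int(1+e)^\al dA=2^{-\ep}\Ea(u)$. They solve
\begin{equation}\label{EL}
\Delta u+|\nabla u|^2u=-\ep\,\nabla\log(1+e)\cdot\nabla u,\qquad \Div(\rho\,u\times\nabla u)=0 .
\end{equation}
Let $z$ be a stereographic coordinate on the domain, with $g=\lambda|dz|^2$. A \emph{target chart} is a stereographic coordinate $w$ in which the round metric is $4|dw|^2/(1+|w|^2)^2$. In an oriented target chart put
\[
u^+=\frac{2w_z}{1+|w|^2},\qquad u^-=\frac{2\,\overline{w_{\bar z}}}{1+|w|^2}.
\]
A change of chart multiplies $u^+$ and $u^-$ by opposite phases. We have $\lambda e=|u^+|^2+|u^-|^2$, $u^+u^-=u_z\cdot u_z$, and
\begin{equation}\label{bog}
E(u)=4\pi\deg u+2\int|u^-|^2\,dx\,dy .
\end{equation}
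Where $w$ and $\nabla\log\lambda$ are bounded, \eqref{EL} gives
\begin{equation}\label{ELw}
w_{z\bar z}=\frac{2\bar w}{1+|w|^2}\,w_zw_{\bar z}+O\big(\ep(|\nabla^2u|+|\nabla u|)\big).
\end{equation}
This holds uniformly under rescaling to smaller scales. So does the small-energy estimate of \cite[\S3]{SU}, which bounds $\|\nabla u\|_{W^{1,4}}$ on a disc by a constant times $\|\nabla u\|_{L^2}$ on a larger disc.

\subsection{Marked rational maps}
We write $\cM$ also for the domain of $W^\flat$. The \emph{nodes} are the marked points, together with $\infty$ in the case of a bubble. Let $\cU\supset\cM$ be the manifold obtained by dropping the conditions on the local degrees. At a node of order $k$, expand the map as $\sum_{i\geqslant1}a_i\z^i$. Here $\z$ is $z-p_j$ or $1/z$, and the target chart is centred at the image of the node and oriented so that the map is holomorphic.

\begin{lemma}\label{l:M}
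The coefficients $a_1,\dots,a_{k-1}$, taken at all the nodes, have independent differentials along $\cM$. In particular $\cM$ is a submanifold of $\cU$. Near each node, a tangent vector $(V,\dot p)$ to $\cM$ at $(\om,p)$ has the form
\begin{equation}\label{tangent}
V=b_j\times\om-d\om(X_j),
\end{equation}
with $b_j\in\R^3$ and $X_j$ a holomorphic vector field. We have $X_j(p_j)=\dot p_j$ and $X_\infty(\infty)=0$, and the derivative of $\log A(\om,p_j)$ is $-k_j\Div X_j(p_j)$.
\end{lemma}

\begin{proof}
Let $X$ be a meromorphic vector field whose only poles are at the nodes, of order at most $k-1$ at a node of order $k$. Then $d\om(X)$ is a holomorphic variation of $\om$. The principal parts of $X$ can be prescribed, and so can its constant term at $\infty$. At the other nodes $\dot p_j$ is free. The variations of the $a_i$ depend on these data in a triangular way, with nonzero diagonal. This proves the first claim.

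Along a path in $\cM$, taking $k$-th roots shows that $\om_t=R_t\circ\om\circ\Psi_t^{-1}$ near a node, where $R_t$ is a rotation and $\Psi_t$ is a local biholomorphism. Then $A$ is multiplied by the Jacobian of $\Psi_t$ at the node, raised to the power $-k$.
\end{proof}

The function $W$ is smooth. The function $W^\flat$ is $C^2$, because the second derivatives of $e\log e$ in the parameters have only logarithmic singularities. It is invariant under complex affine maps of $\C$ and rotations of the target. We denote by $G$ the connected symmetry group of $W$ or of $W^\flat$.

\subsection{Bubble trees}\label{s:tree}
A \emph{frame} is a sequence of coordinates $z_*$ with $z=x_n+r_nz_*$, where $x_n$ converges in $\C$ and $r_n\to0$. Its \emph{scale} is $s=\lambda(x_n)^{1/2}r_n$. We choose $z$ so that no energy concentrates at $\infty$.

\begin{theorem}[\cite{SU}, {\cite[Theorem 1.1, Lemma 4.1]{LZ}}; see also \cite{BR}]\label{t:LZ}
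Let $u_n$ be $\al_n$-harmonic, with $\al_n\downarrow1$ and $E_{\al_n}(u_n)$ bounded. Along a subsequence there are finitely many mutually inequivalent frames $(x_n^i,r_n^i)$ in which $u_n$ converges, off finite sets, to nonconstant harmonic spheres $\om^i$. Moreover $E(u_n)\to E(u)+\sum_iE(\om^i)$, and $\rho\to1$ uniformly.
\end{theorem}

We arrange the bubbles in a tree in the usual way, passing to subsequences freely. The root $o$ has coordinate $z_o=z$, scale $s_o=1$ and map $\om_o=u$. Suppose that, in the coordinate $z_v$ of a vertex $v$, energy $4\pi d_c$ concentrates at a point $p_c$. We give $v$ a child $c$. Its frame $z_c$ is centred at one of the bubbles concentrating at $p_c$, and has radius $\max_i(r_n^i+|x_n^i-x_n|)$, the maximum being over those bubbles.

In this frame $u_n$ converges to a harmonic map $\om_c$, and the limiting energy measure has total mass $4\pi d_c$. Either $\om_c$ is nonconstant or $c$ has at least two children, so the process ends. A vertex with constant map is a \emph{ghost}. Away from the nodes, the convergence holds in $W^{2,4}_{\rm loc}$, by \eqref{EL}.

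Translate $z_v$ so that $z_v=t_nz_c$. The \emph{neck} of $c$ is the annulus $Rt_n\leqslant|z_v|\leqslant1/R$. Its energy tends to zero as first $n\to\infty$ and then $R\to\infty$. The ratio of scales is $\delta_c=s_c/s_v$.

\section{The Hopf differential}\label{s:hopf}

Define the quadratic differential $\phi_n\,dz^2$ and the function $h_\ep$ by
\[
\phi_n=-\frac{2\al\rho}{\ep}\,u_n^+u_n^-,\qquad h_\ep(e)=\rho e-\frac{\rho-1}\ep .
\]
Then $h_\ep'=\al\rho e/(1+e)$, and $h_\ep(e)\to h(e):=e-\log(1+e)$. Stationarity of $\cF$ under the flow of the vector field with complex component $\xi$ reads
\[
\re\int\big(4\al\rho\,u^+u^-\,\xi_{\bar z}+2\ep\,h_\ep(e)\,(\lambda\xi)_z\big)\,dx\,dy=0 .
\]
Therefore
\begin{equation}\label{hopf}
\partial_{\bar z}\phi_n=\lambda\,\partial_z\big(h_\ep(e)\big).
\end{equation}

\begin{lemma}\label{l:hopf}
In the coordinate of each vertex, $\phi_n$ converges locally uniformly away from the nodes. At a vertex other than the root, the limit is $\phi=\partial_z\big(\frac1{\pi z}*\mu\big)$, where $\mu$ is the limiting energy measure. On the neck of $c$,
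\begin{equation}\label{neck}
u_n^+u_n^-=\frac{2d_c\,\ep}{z^2}\,(1+o(1)),
\end{equation}
uniformly as first $n\to\infty$ and then $R\to\infty$.
\end{lemma}

\begin{proof}
We have $0\leqslant(\rho-1)/\ep\leqslant\rho\log(1+e)\leqslant C\sqrt e$. Hence the measures $h_\ep(e)\,dA$ converge to $h(e(u))\,dA+\nu$. In any frame they have the same limit $\mu$ as the energy measures.

There is no nonzero holomorphic quadratic differential on $S^2$, so the operator $\bar\partial$ in \eqref{hopf} has a continuous left inverse on distributions. Thus $\phi_n$ converges in distributions.

Let $m_n=\chi\lambda h_\ep(e)$, where the cut-off $\chi$ is $1$ on a large disc. On that disc
\[
\phi_n=\partial_z\Big(\frac1{\pi z}*m_n\Big)-\frac1{\pi z}*\big((\log\lambda)_z\,m_n\big)+f_n .
\]
Here $f_n$ is holomorphic and bounded in distributions, hence locally bounded. In a frame the last two terms acquire factors $r_n$ and $r_n^2$, and tend to zero in distributions. The first term tends to $\partial_z(\frac1{\pi z}*\mu)$. Indeed, the masses are bounded, and $\partial_z(\frac1{\pi z}*\varphi)$ is continuous and vanishes at infinity for each test function $\varphi$.

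Away from the atoms, the right side of \eqref{hopf} is bounded in $L^4_{\rm loc}$ in each of these coordinates. The convergence is therefore locally uniform there.

Finally, consider a frame concentric with a neck, whose radius is much larger than the inner radius and much smaller than the outer one. There $\mu=4\pi d_c\delta_0$, so $\phi=-4d_c/z^2$. Since this holds for every such frame, \eqref{neck} follows.
\end{proof}

\begin{lemma}\label{l:small}
If $\om_v$ is holomorphic and nonconstant, then $u_n^-=O(\ep)$ locally uniformly away from the nodes of $v$. The same holds for $u_n^+$ if $\om_v$ is antiholomorphic and nonconstant.
\end{lemma}

\begin{proof}
Away from the branch points this follows from the bound on $\phi_n$. Near a branch point that is not a node, \eqref{ELw} shows that $F=\overline{w_{\bar z}}$ satisfies $|F_{\bar z}|\leqslant C|F|+\ep f_n$, with $f_n$ bounded in $L^4$. On a disc $D$ of small radius $r$, subtract from $F$ the Cauchy transform of $F_{\bar z}$ and apply the maximum principle. This gives
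\[
\sup_D|F|\leqslant\sup_{\partial D}|F|+Cr\sup_D|F|+C\ep .\qedhere
\]
\end{proof}

\begin{proposition}\label{p:crit}
If $\om_v$ is nonconstant then, marked with the points $p_c$ and weights $d_c$ of its children, it is a critical point of $W$ when $v=o$ and of $W^\flat$ otherwise.
\end{proposition}

\begin{proof}
We may assume that $\om=\om_v$ is holomorphic. Put $s=s_v$ and use the metric $s^{-2}g$. Then $u_n$ is critical for $\int(s^2+e)^\al dA$. Write
\[
(s^2+e)^\al=s^2+e+\ep\,\Gamma_n(e),
\]
and let $H$ denote the integral term in \eqref{W} or \eqref{Wflat}. Since $\rho\to1$, we have $s^\ep\to1$. It follows that $(e\Gamma_n'-\Gamma_n)\,dA$ converges to the corresponding measure for $H$ and $\om$, plus $4\pi\sum_cd_c\delta_{p_c}$. Away from the nodes, $\Gamma_n(e)$ and $\Gamma_n'(e)\nabla u_n$ converge locally uniformly to the corresponding quantities for $H$ and $\om$.

Suppose first that $v=o$. Let $(V,\dot p)$ be tangent to $\cM$, and let $D_c$ be small discs about the nodes. Choose deformations $u_{n,t}$ of $u_n$ that equal $R_{c,t}\circ u_n\circ\Psi_{c,t}^{-1}$ near $\overline{D_c}$, where $R_{c,t}$ and $\Psi_{c,t}$ are generated by $b_c$ and $X_c$ from \eqref{tangent}. Using cut-offs and projection onto $T_{u_n}S^2$, we arrange that $\partial_tu_{n,t}\to V$ in $W^{1,2}$ outside the discs.

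The integral of $|u^-_{n,t}|^2$ over $\Psi_{c,t}(D_c)$ does not depend on $t$. Outside the discs, $u_n^-=O(\ep)$, and $\partial_tu^-_{n,t}\to0$ in $L^2$ because $V$ is holomorphic. So \eqref{bog} gives $\frac d{dt}E(u_{n,t})=o(\ep)$, and hence
\[
\frac d{dt}\int\Gamma_n(e(u_{n,t}))\,dA\to0 .
\]
The region $\Psi_{c,t}(D_c)$ contributes $-\int_{D_c}(e\Gamma_n'-\Gamma_n)\Div X_c\,dA$ to this derivative. The contribution of the remaining region converges to that for $\om$. In the limit we obtain
\[
dH(V)-4\pi\sum_cd_c\Div X_c(p_c)=0 .
\]
By Lemma~\ref{l:M} this says that $dW(V,\dot p)=0$.

Now let $v\neq o$. After subtracting an infinitesimal symmetry of $W^\flat$, we may assume that $b_\infty=0$ and that the component of $X_\infty$ is $O(1/z)$. Then $A(\om,\infty)$ has derivative zero. Repeat the argument with $X_\infty$ cut off on the annulus $R\leqslant|z|\leqslant2R$. There $|u_n^+u_n^-|\leqslant C\ep R^{-2}$ by \eqref{neck}, and the derivative of the cut-off field is $O(R^{-2})$. So this annulus adds $\ep\,O(R^{-2})+o(\ep)$ to $\frac d{dt}E$. The change in $dH(V)$ also tends to zero as $R\to\infty$.
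\end{proof}

\section{Matching across the necks}\label{s:neck}

By \eqref{neck}, neither $u_n^+$ nor $u_n^-$ vanishes on the neck of $c$. Each circle $|z|=r$ in the neck has a small image. Using a target chart centred on this image, let $\kappa_c$ be the winding number of $zu_n^+$ around the circle. It depends neither on the chart nor on $r$. The winding number of $zu_n^-$ is $-\kappa_c$.

Suppose that the neck meets a nonconstant component at a point of local degree $k$. Convergence to that component gives
\begin{equation}\label{kappa}
\kappa_c=\begin{cases}
k&\text{for a holomorphic parent or an antiholomorphic child,}\\
-k&\text{for an antiholomorphic parent or a holomorphic child.}
\end{cases}
\end{equation}

It remains to deal with the ghosts. At a ghost $c\neq o$ we have $\nabla u_n\to0$ away from the nodes, and $\phi=-4\sum_{c'}d_{c'}(z-p_{c'})^{-2}$, summed over the children $c'$. Consequently
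\begin{equation}\label{big}
|u_n^\pm|/\ep\to\infty\quad\text{locally uniformly off the nodes and the zeros of }\phi .
\end{equation}

\begin{lemma}\label{l:bounded}
The numbers $\kappa_c$ are bounded independently of $n$.
\end{lemma}

\begin{proof}
We argue by induction from the leaves. By \eqref{kappa} we may assume that $c$ is a ghost. Let $m_b^\pm$ be the winding number of $u_n^\pm$ around a small disc about a zero $b$ of $\phi$. Then $m_b^++m_b^-$ is the order of this zero, and
\[
\kappa_c-1=\sum_{c'}(\kappa_{c'}-1)+\sum_bm_b^+ .
\]
So it suffices to show that $m_b^\pm\geqslant0$. On the disc, \eqref{ELw} and the Cauchy transform give $w_z=e^{\beta}(F+O(\ep))$, with $\beta$ continuous and bounded and $F$ holomorphic. By \eqref{big} and Rouch\'e's theorem, $m_b^+$ is the number of zeros of $F$. The same argument applies to $m_b^-$.
\end{proof}

From now on we take the $\kappa_c$ independent of $n$.

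\begin{lemma}\label{l:ghost}
Let $c\neq o$ be a ghost. In a target chart centred on its image, there are numbers $m_n^\pm$ with $m_n^\pm/\ep\to\infty$ such that $u_n^\pm/m_n^\pm$ converges, locally uniformly away from the nodes, to the derivative of a nonconstant rational function $f^\pm$.
\end{lemma}

\begin{proof}
Give $S^2$ conformal metrics in which the necks are flat cylinders, and which converge on each punctured component to a metric with cylindrical ends. In this proof $|u_n^+|$ denotes the norm of the form $u_n^+dz$ in these metrics. Fix a point $x^0$ of the ghost where $\phi\neq0$, and fix $K>\max|\kappa_{c'}|$, the maximum being over all necks. Let $x_n$ maximise
\[
|u_n^+(x)|\,e^{-K\dist(x,x^0)}
\]
over $S^2$, and put $m_n^+=|u_n^+(x_n)|$. Then $m_n^+/\ep\to\infty$ by \eqref{big}, and $|u_n^+|\leqslant m_n^+e^{K\dist(\cdot,x_n)}$.

We claim that $\dist(x_n,x^0)$ is bounded. Suppose not. The pointed limit at $x_n$ is a punctured component or an infinite cylinder. Along the end that leads to $x^0$ we have
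\begin{equation}\label{decay}
|u_n^+|\leqslant Cm_n^+e^{-K\dist(\cdot,x_n)} .
\end{equation}
The limit is not a nonconstant antiholomorphic component, by Lemma~\ref{l:small}. It is not a nonconstant holomorphic component, because by \eqref{kappa} such a component decays at a rate less than $K$.

In the remaining cases $\nabla u_n\to0$ locally. Then \eqref{ELw} gives $\partial_{\bar z}(w_z/m_n^+)\to0$ in $L^4_{\rm loc}$. Hence $u_n^+dz/m_n^+$ converges locally uniformly to a nonzero holomorphic form of at most exponential growth, that is, to a meromorphic form. By \eqref{decay}, its winding number around the end leading to $x^0$ is at least $K$ in absolute value. This contradicts the choice of $K$, and proves the claim.

The same compactness argument now shows that, on the ghost $c$, $u_n^+/m_n^+$ converges to a nonzero rational function $\eta^+$. In the same way $u_n^-/m_n^-\to\eta^-$.

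We must show that $\eta^\pm$ have no residues. Take a small circle about a node, avoiding the zeros of $\eta^\pm$. Near it $|\nabla u_n|$ is comparable to $\max m_n^\pm$, and this quantity also controls $\|\nabla^2u_n\|_{L^4}$. Thus $\nabla\log\rho=O(\ep)$ in $L^4$, and $\rho$ is constant on the circle up to $O(\ep)$. The conservation law in \eqref{EL}, applied on the disc bounded by the circle, now gives
\[
\oint\big(\partial_\tau u_n\pm u_n\times\partial_{\mathbf n}u_n\big)\,ds=O(\ep),
\]
where $\tau$ and $\mathbf n$ are the unit tangent and normal. In the target chart the two integrands are the tangent vectors $2w_z\,dz$ and $2w_{\bar z}\,d\bar z$. The chart frame converges to a constant one. Dividing by $m_n^\pm$, we get $\oint\eta^\pm dz=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tree}]
Part (i) is Proposition~\ref{p:crit}.

For (ii) it suffices, by \eqref{kappa}, to show that $|\kappa_c|\leqslant d_c$. We use induction from the leaves. If $\om_c$ is nonconstant, then $|\kappa_c|\leqslant|\deg\om_c|\leqslant d_c$. Let $c$ be a ghost with, say, $\kappa_c>0$. The derivative of $f^-$ behaves like $z^{-\kappa_c-1}$ at $\infty$ and like $(z-p_{c'})^{-\kappa_{c'}-1}$ at $p_{c'}$. So $f^-$ is finite at $\infty$, with local degree $\kappa_c$ there, and its poles are the nodes with $\kappa_{c'}>0$. Hence
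\[
\kappa_c\leqslant\deg f^-=\sum_{\kappa_{c'}>0}\kappa_{c'}\leqslant\sum_{c'}d_{c'}=d_c .
\]
If $\kappa_c<0$ we use $f^+$ instead.

The first assertion of (iii) follows from \eqref{kappa}. For the scale, assume that the parent is holomorphic, and normalise $z$ so that its limiting metric is $|dz|^2$ at the node. Rescale a dyadic annulus of the neck to unit size, centre the target chart on its image, and let $\sigma^2$ be the energy of a slightly larger annulus. By \eqref{neck}, $\ep/|w_z|\leqslant C|u_n^-|\leqslant C\sigma$. Since $|w|\leqslant C\sigma$, equation \eqref{ELw} gives
\[
\big\|\partial_{\bar z}\log(z^{1-k}w_z)\big\|_{L^4}\leqslant C\sigma^2 ,
\]
and the logarithm is single valued. So the mean of $\log|z^{1-k}u_n^+|$ over circles varies by $O(\sigma^2)$ across the annulus. Summing, its variation across the whole neck tends to zero.

At the outer end, $|z^{1-k}u_n^+|$ is asymptotic to $k\sqrt A$. At the inner end, $|u_n^-|$ is asymptotic to $k\sqrt{A'}\,\delta_n^k|z|^{-k-1}$, so by \eqref{neck} $|z^{1-k}u_n^+|$ is asymptotic to $2d\ep/(k\sqrt{A'}\delta_n^k)$. Equating the two proves (iii).
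\end{proof}

\section{Gluing and the Morse index}\label{s:glue}

Let $K$ be a compact set of critical points of a $C^2$ function, lying in one level set and isolated from the other critical points. It is an isolated invariant set of the gradient flow. We call $K$ \emph{essential} if its Conley index \cite{Co} has nonzero rational cohomology. A nondegenerate critical point is essential. So are a local minimum that is an isolated critical point, and a circle carrying a constant function. Products of essential sets are essential for the sum of the functions. By continuation of the index, functions converging in $C^2$ to the given one have critical points approaching an essential set.

Fix a finite rooted tree. Attach a space $\cM_o$ with the function $W_o=W$ to the root, and a space of bubbles $\cM_v$ with $W_v=W^\flat$ to every other vertex. We require that holomorphic and antiholomorphic spaces alternate along the edges, and that the marked points of $v$ correspond to its children $c$. The order $k_c$ and weight $d_c$ of such a point must equal the order at $\infty$ and the total weight of $\cM_c$. Let $D_v$ be the absolute value of the degree at $v$. A \emph{slice} is a contractible submanifold $S_v\subset\cM_v$ whose tangent spaces, together with those of the $G_v$-orbits, span $T\cM_v$.

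\begin{theorem}\label{t:glue}
For each $v$, let $K_v$ be an essential set for the restriction of $W_v$ to a slice $S_v$, with $K_o$ a point. Then for all $\al$ close to $1$ there are $\al$-harmonic maps $u_\al$ with bounded $\al$-energy. As $\al\downarrow1$ they subconverge to bubble trees modelled on the given tree, with root $K_o$ and with bubbles in $G_vK_v$.

Suppose that each $K_v$ is a nondegenerate critical point on $S_v$, and that exactly $m$ of the bubbles are not fixed by a circle in $G_v$. Then $u_\al$ can be chosen with
\[
\iota\leqslant\ind u_\al\leqslant\iota+m,\qquad \iota=\sum_v\ind_{K_v}W_v+\sum_{c\neq o}(2k_c-1).
\]
\end{theorem}

The proof occupies the rest of this section. We put $L=|\log\ep|$. The letter $\gamma$ denotes a positive constant that may decrease from line to line, so $\ep^\gamma$ absorbs powers of $L$.

\subsection{Approximate solutions}
At every node choose a target chart as in Lemma~\ref{l:M}, depending smoothly on the map. By that lemma, near $K_v$ the slice extends to a submanifold $\tilde S_v\subset\cU_v$. Its coordinates are a point $y_v\in S_v$ and the Taylor coefficients of order less than $k$ at each node of order $k$. Take a point $(\om_v,p)\in\tilde S_v$ for each $v$.

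Let $c$ be a child of $v$, and write $k=k_c$. Given $t=t_c\in\C^*$ and an angle $\theta_c$, define the coordinate $z_c$ by $z:=z_v-p_c=tz_c$. Let $w$ and $w'$ be the target charts of the parent and the child at this node. They have opposite orientations, so we can rotate $\om_c$ to make $w=\overline{e^{i\theta_c}w'}$. We do this from the root outwards, and keep the name $\om_c$ for the rotated map. In the chart $w$, the two maps are $f(z)$ and $\overline{\tilde f(t/z)}$, where
\[
f(z)=\sum_{j\geqslant1}a_jz^j,\qquad \tilde f(\z)=\sum_{j\geqslant1}b_j\z^j .
\]
Fix a small $r_0$, and a cut-off $\chi$ that is $1$ for $|z|\leqslant r_0/2$ and $0$ near $|z|\geqslant r_0$. Define $U\colon S^2\to S^2$ on the neck $|t|/r_0\leqslant|z|\leqslant r_0$ by
\[
w=\chi(t/z)\,f(z)+\chi(z)\,\overline{\tilde f(t/z)} .
\]
The complement of the necks has one component for each vertex $v$, its \emph{thick part}. There we set $U=\om_v(z_v)$.

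Let $a_k^0,b_k^0$ be the values of $a_k,b_k$ for the maps $y_v,y_c$. In place of $t$, $\theta_c$ and the lower coefficients, we use the parameters $\arg t$ and
\begin{equation}\label{param}
\sigma_c=-\frac{4a_k^0b_k^0t^k}{\ep},\qquad x_j=\frac{2a_j|t|^{j/2}}{\sqrt\ep},\qquad x_j'=\frac{2b_jt^j}{|t|^{j/2}\sqrt\ep}\qquad(1\leqslant j<k).
\end{equation}
Let $\xi$ denote all these parameters together with the $y_v$. It ranges over a small neighbourhood of the compact set
\[
K=\{\,y_v\in K_v,\quad \sigma_c=2d_c/k_c^2,\quad x=x'=0,\quad \arg t_c\text{ arbitrary}\,\}.
\]
Thus $|t|$ is comparable to $\ep^{1/k}$. The scales are given by $s_o=1$ and $s_c=\delta_cs_v$, where $\delta_c=|t_c|$, multiplied by $\lambda(p_c)^{1/2}$ if $v=o$. With $A=A(y_v,p_c)$ and $A'=A(y_c,\infty)$ we have
\begin{equation}\label{scale}
\sqrt{AA'}\,\delta_c^{\,k}=\ep|\sigma_c| .
\end{equation}

Choose a conformal metric $\hat g=\varrho^{-2}g$, smooth in $\xi$, that equals $|dz|^2/|z|^2$ on the necks. On each thick part it should be independent of $\ep$ when written in the coordinate $z_v$. It has bounded geometry and area $O(L)$. All norms below refer to $\hat g$.

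For nearby values of $\xi$, we identify the spheres by diffeomorphisms that preserve $z_c$ on the neck of $c$. On the thick part of $v$ they preserve $z_v$, except on a fixed annulus next to the neck of each child. Derivatives in $\xi$ are taken after this identification. Then $\hat g$ and $U$ are bounded in every $C^m$, jointly in space and in $\xi$, independently of $\ep$. The same is true of the derivatives of $\log\varrho$.

Cutting each neck along $|z|^2=|t|$ divides the sphere into pieces $\Omega_v$.

\begin{lemma}\label{l:approx}
The tension field $\tau(U)$, and its derivatives in space and in $\xi$, are $O(\ep^{1/2+\gamma})$. As functions of $\xi$, in $C^2$, we have $E(U;\Omega_v)=4\pi D_v+O(\ep^\gamma)$ and
\[
E(U)=4\pi\sum_vD_v+4\pi\ep\sum_c\re\Big(k_c\sigma_c-\sum_{j<k_c}jx_jx_j'\Big)+O(\ep^{1+\gamma}).
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to consider the half-neck $|t|^{1/2}\leqslant|z|\leqslant r_0$. For $j<k$, \eqref{param} gives $|a_j|+|b_j|\leqslant C|t|^{(k-j)/2}$. Hence
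\[
|f(z)|\leqslant C|z|^k,\qquad|\tilde f(t/z)|\leqslant C|t|^{(k+1)/2}/|z|\leqslant C|z|^k ,
\]
and the same bounds hold for all derivatives in $\log z$ and in $\xi$. Where $\chi(z)=1$ we have $w_{z\bar z}=0$, so the tension is bounded by
\[
C|w|\,|zw_z|\,|zw_{\bar z}|\leqslant C|z|^{2k-1}|t|^{(k+1)/2}.
\]
The cut-off also contributes $O(|t|^{(k+1)/2})$. This proves the first claim.

Orient the target so that $\om_v$ is holomorphic. The energy on $\Omega_v$ is the signed area of the image plus $2\int|U^-|^2$. The signed area is $4\pi D_v$ minus the areas enclosed by the images of the cutting circles. On the cutting circle,
\[
w=\sum_j\big(a_j+\bar b_j(\bar t/|t|)^j\big)z^j .
\]
So our half-neck contributes
\[
-4\pi\sum_{j\leqslant k}j|t|^j\,\big|a_j+\bar b_j(\bar t/|t|)^j\big|^2+8\pi\sum_{j\leqslant k}j|t|^j|b_j|^2+O(L|t|^{k+1}).
\]
The other half gives the same expression with $a$ and $b$ interchanged. The sum is $-16\pi\re\sum_{j\leqslant k}ja_jb_jt^j+O(\ep^{1+\gamma})$. By \eqref{param}, this gives the expansions in $C^0$. All $\xi$-derivatives of the errors are $O(L)$. Interpolation between $C^0$ and $C^m$, with $m$ large, gives the expansions in $C^2$.
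\end{proof}

\subsection{Reduction to finite dimensions}
Let $\mathcal N$ be the space of families $(V_v)$, where $V_v$ is a holomorphic variation of $\om_v$ and $V_v(p_c)=V_c(\infty)$ along each edge. Its dimension is constant, because $V_c(\infty)$ can be prescribed. Choose bump functions $\chi_v\geqslant0$ in the thick parts, away from the annuli above. Put
\[
\cZ=\Big\{\sum_v\chi_vV_v:(V_v)\in\mathcal N\Big\}.
\]
Let $\cZ^\perp$ be the space of sections $\psi$ of $U^*TS^2$ that are $L^2$-orthogonal to $\cZ$. The second variation of $E$ along $\sqrt{1-|\psi|^2}\,U+\psi$ is
\[
Q(\psi)=\int|\nabla\psi|^2-|\nabla U|^2|\psi|^2 .
\]

\begin{lemma}\label{l:coercive}
For small $\ep$ and $\psi\in\cZ^\perp$, we have $Q(\psi)\geqslant L^{-C}\|\psi\|_{W^{1,2}}^2$.
\end{lemma}

\begin{proof}
Let $\|\psi\|_{W^{1,2}}=1$, and let $I$ be the integral of $|\nabla\psi|^2$ over the middle thirds of the necks. Each middle third contains a cylinder of length one on which this integral is at most $CI/L$. On that cylinder, interpolate so that $\psi$ equals its mean value along the central circle. Cut along these circles, extend by these constants over the missing discs, and project onto $T_{\om_v}S^2$. This gives a section $\psi_v$ on each closed component.

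On the piece belonging to $v$, the maps $U$ and $\om_v$ differ by $O(\ep^\gamma)$ in $C^1$. Also $|\nabla U|=O(\ep^\gamma)$ on the middle thirds. So, if $Q_v$ is the second variation of $E$ at $\om_v$,
\[
Q(\psi)\geqslant\sum_vQ_v(\psi_v)-CI/L-O(\ep^\gamma).
\]
By \eqref{bog}, $Q_v$ is nonnegative and its kernel consists of the holomorphic variations. Write $\psi_v=V_v+\psi_v'$, with $V_v$ in the kernel and $\psi_v'$ orthogonal to it. Put $N^2=\sum_v\|\psi'_v\|^2$, using the $W^{1,2}$ norm of a fixed round metric on each closed component. Then $\sum_vQ_v(\psi_v)\geqslant cN^2$. The $V_v$ are nearly constant on the middle thirds, so $I\leqslant CN^2+CI/L+O(\ep^\gamma)$. Therefore
\[
Q(\psi)\geqslant cN^2-O(\ep^\gamma).
\]

The mean of $\psi_v'$ over a cutting circle is $O(\sqrt L\,N)$. Hence
\[
|V_v(p_c)-V_c(\infty)|\leqslant C\sqrt L\,N+O(\ep^\gamma).
\]
Since $\psi\in\cZ^\perp$, the pairing of $(V_v)$ with $\cZ$ obeys the same bound. By unique continuation, these two conditions control $(V_v)$. The Poincar\'e inequality along the necks now gives $1\leqslant L^C(N+\ep^\gamma)$. So $N\geqslant L^{-C}$, and the lemma follows.
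\end{proof}

Write $\cF=\operatorname{Area}(g)+E+\ep\mathcal H$. With $q=\varrho^2+e_{\hat g}(u)$, we have
\[
\mathcal H(u)=\int q\,\frac{(q/\varrho^2)^\ep-1}{\ep}\,dA_{\hat g}.
\]
Note that $\ep^C\leqslant\varrho\leqslant C$. Regard the integrand as a function of $(\log\varrho,\nabla u)$, with $|\nabla u|\leqslant C$. The first derivatives of $q$ are $O(\sqrt q)$. It follows that the integrand and its first two derivatives are $O(L)$, and that they differ by $O(\ep L^2)$ from those of $q\log(q/\varrho^2)$.

The gradient of $\psi\mapsto\cF(\sqrt{1-|\psi|^2}\,U+\psi)$ has the form $-\tau(U)+J\psi+B(\psi)$, where $J$ is the operator of $Q$. On the ball $\|\psi\|_{W^{2,4}}\leqslant\ep^{1/2}$, the bounds above give
\[
\|B(\psi)\|_{L^4}\leqslant\ep L^C,\qquad\|B(\psi)-B(\psi')\|_{W^{-1,2}}\leqslant C\ep^{1/2}\|\psi-\psi'\|_{W^{1,2}} .
\]
By Lemma~\ref{l:coercive} and local elliptic estimates, the inverse of $J$ on $\cZ^\perp$ has norm at most $L^C$, both from $W^{-1,2}$ to $W^{1,2}$ and from $L^4$ to $W^{2,4}$. So $\psi\mapsto J^{-1}(\tau(U)-B(\psi))$ preserves the ball in $\cZ^\perp$, and is a contraction for the $W^{1,2}$ distance. The ball is complete for that distance.

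We obtain a unique $\psi_\xi$ in the ball that is critical within $\cZ^\perp$, and
\begin{equation}\label{psi}
\|\psi_\xi\|_{C^1}\leqslant C\|\psi_\xi\|_{W^{2,4}}\leqslant\ep^{1/2+\gamma}.
\end{equation}
It is smooth, by elliptic regularity. The Hessian in $\psi$ at $\psi_\xi$ is still coercive, with constant $L^{-C}$. So, for fixed $\ep$, the implicit function theorem shows that $\psi_\xi$ depends smoothly on $\xi$. Put
\[
u_\xi=\sqrt{1-|\psi_\xi|^2}\,U+\psi_\xi,\qquad\Phi(\xi)=\cF(u_\xi).
\]

\begin{lemma}\label{l:expand}
There are constants $C_\ep$ such that $(\Phi-C_\ep)/\ep$ converges in $C^2$, near $K$, to
\[
\Phi_0=\sum_vW_v(y_v)+4\pi\sum_c\Big(k_c\re\sigma_c-\frac{2d_c}{k_c}\log|\sigma_c|-\re\sum_{j<k_c}jx_jx_j'\Big).
\]
\end{lemma}

\begin{proof}
Transport $\psi\in\cZ^\perp$ to nearby parameters by projecting first onto $T_US^2$ and then onto $\cZ^\perp$. This makes $\cF$ a function of $(\xi,\psi)$, and
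\[
d\Phi=\partial_\xi\cF,\qquad d^2\Phi=\partial_\xi^2\cF-\partial_{\xi\psi}\cF\,(\partial_\psi^2\cF)^{-1}\,\partial_{\psi\xi}\cF .
\]
By Lemma~\ref{l:approx} and \eqref{psi}, $\partial_{\xi\psi}\cF=O(\ep^{1/2+\gamma})$ in $W^{-1,2}$. So the last term is $O(\ep^{1+\gamma})$, and we may hold $\psi$ fixed. For the same reasons, $E(u)-E(U)=O(\ep^{1+\gamma})$ in $C^2$.

It remains to expand $\mathcal H$. On $\Omega_v$ write $\varrho=s_v\varrho_v$. For $v\neq o$ we have $\int_{\Omega_v}q=4\pi D_v+O(\ep^\gamma)$ in $C^2$. Also $\sum_vD_v\log s_v=\sum_cd_c\log\delta_c$. Hence, in $C^2$,
\[
\mathcal H=-8\pi\sum_cd_c\log\delta_c+\sum_v\int_{\Omega_v}q\log(q/\varrho_v^2)\,dA_{\hat g}+O(\ep^\gamma).
\]
We claim that the integral over $\Omega_v$ converges in $C^2$ to the integral term of $W_v(y_v)$.

On a half-neck, let $r$ be $|z|$ or $|t/z|$, whichever is larger. Since $x$, $x'$ and $r_0$ are small, \eqref{psi} and the bounds in the proof of Lemma~\ref{l:approx} give
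\[
cr^{2k}\leqslant q\leqslant Cr^2,\qquad|\partial_\xi q|^2\leqslant Cr^2q,\qquad|\partial_\xi^2q|\leqslant Cr^2,\qquad|\log\varrho_v|\leqslant C|\log r| .
\]
So the integrand and its first two $\xi$-derivatives are $O(r^2|\log r|)$.

On a compact subset of the punctured component, $q$ converges with two $\xi$-derivatives, at the rate $\ep^\gamma$, to its value $q_0$ for $y_v$. Since also $|\log q|\leqslant CL$, we get $|\log q|\leqslant C(1+|\log q_0|)$. Moreover $|\partial_\xi q|^2/q$ is bounded. The integrands are thus uniformly integrable, and the claim follows.

Finally, by \eqref{scale},
\[
-8\pi d_c\log\delta_c=\frac{8\pi d_c}{k_c}\,(L-\log|\sigma_c|)+\frac{4\pi d_c}{k_c}\log(AA').
\]
The last terms are exactly the node terms of the functions $W_v$. Adding the expansion of $E(U)$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:glue}}
The term of $\Phi_0$ belonging to $c$ has a nondegenerate critical point at $\sigma_c=2d_c/k_c^2$, $x=x'=0$. Its index is $1+2(k_c-1)$. The function $\Phi_0$ does not depend on $\arg t_c$. So $K$ is essential, and $\Phi$ has critical points $\xi$ that approach $K$ as $\ep\to0$. We show that $u=u_\xi$ is $\al$-harmonic.

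Let $\Pi Y$ be the $L^2$ projection onto $\cZ$ of a variation $Y$ of $u$. By the choice of $\psi_\xi$, $d\cF(u)$ vanishes on $\ker\Pi$. It vanishes on the variations induced by $\dot\xi$, because $\xi$ is critical. It also vanishes on those induced by Killing fields of the domain and the target. It is therefore enough to prove that $\Pi$ maps the span of the last two kinds of variation onto $\cZ$.

Describe such a variation by $\dot y_v$, $\dot a_j$, $\dot b_j$, $\dot t_c/t_c$, $\dot\theta_c$ and the two Killing fields. If these are bounded, then $|\dot\xi|\leqslant C\ep^{-1/2}$. Let $X_v$ be the velocity field, on the fixed sphere, of the coordinate system $z_v$, written in that coordinate. Thus $X_o$ is the Killing field of the domain. Each $X_v$ is a polynomial of degree at most two. Differentiating $z_v=p_c+t_cz_c$ gives
\[
X_c'(0)=X_v'(p_c)+\dot t_c/t_c,\qquad X_c''=t_cX_v'',
\]
together with
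\[
\mathcal E_c:=X_v(p_c)+\dot p_c-t_cX_c(0)=0 .
\]
By \eqref{psi}, on the support of $\chi_v$ the variation is
\[
Y_v=\dot\om_v-d\om_v(X_v)+o(1).
\]
Now regard the numbers $X_c(0)$ as further free variables, and consider the linear map that sends all the variables to $(\Pi Y,(\mathcal E_c))$.

Along a subsequence, this map converges as $\ep\to0$. In the limit $t_c=0$, and the $X_c$ are arbitrary affine fields. The pair formed by $Y_v$ and the $\mathcal E_c$ of its children is then a tangent vector to $\cU_v$. Since $T\tilde S_v$ and the $G_v$-orbit span $T\cU_v$, these tangent vectors are subject only to the matching conditions
\[
Y_c(\infty)=Y_v(p_c)+d\om_v(\mathcal E_c).
\]
Indeed, any infinitesimal rotations of the components that respect the matching are produced by the $\dot\theta_c$ and the rotation of the root. The matching conditions can be solved for any $(\mathcal E_c)$, and we may add any element of $\mathcal N$ to a solution. So the limiting linear map is onto.

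The map is therefore onto for small $\ep$. Restricting it to $\mathcal E_c=0$ proves the claim about $\Pi$. Hence $u$ is $\al$-harmonic. The asserted convergence and the energy bound follow from \eqref{psi} and Lemma~\ref{l:expand}.

Now suppose that all the $K_v$ are nondegenerate. If the bubble $c$ is fixed by a circle in $G_c$, we set $\arg t_c=0$ throughout. The argument above is unaffected. We lose the freedom to choose $\operatorname{Im}X_c'(0)$, but the generator of the circle lets us prescribe this number without changing $(Y_c,\mathcal E)$.

Every smooth variation of $u$ is induced by some $(\dot\xi,\dot\psi)$, up to Killing fields, and these are null directions for the Hessian. So $\ind u$ is the index of the Hessian of $\cF(\xi,\psi)$. The $\psi$-block is positive definite, so this equals the index of $d^2\Phi$. On $K$ the form $d^2\Phi_0$ has index $\iota$ and nullity $m$. Lemma~\ref{l:expand} gives the stated bounds. \qed

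\section{Proof of Theorem \ref{t:main}}\label{s:pf}

Part (a) follows from Theorem~\ref{t:LZ}, Proposition~\ref{p:crit} and Theorem~\ref{t:tree}(ii).

For (b), let $S_o$ be a small ball through $(u,p)$ complementary to its orbit, and let $K_o=\{(u,p)\}$. At each $p_j$ attach the tree of bubbles given by Proposition~\ref{p:models} for $(k_j,d_j)$, reflected if necessary so that the orientations alternate. Then apply Theorem~\ref{t:glue}.

If $k_j=1$, this tree is a chain of $d_j$ bubbles of degree one, each fixed by a circle. The last has index $0$ and the others have index $2$. Each of the $d_j$ necks adds $1$. The total is $3d_j-2$.

For (c), fix the degree, the orders and the weights, and consider the metrics $e^{2\varphi}g$. Rotations of the target act freely on $\cM$. We show that the equation $dW=0$ on $\cM/SO(3)$ is cut out transversally when $\varphi$ is allowed to vary. From \eqref{W}, the derivative of $W$ in the direction $\dot\varphi$ is
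\[
-2\int\dot\varphi\,d\mu_{u,p},\qquad\text{where }\ \mu_{u,p}=h(e(u))\,dA+4\pi\sum_jd_j\delta_{p_j}.
\]
So it suffices to show that $(u,p)\mapsto\mu_{u,p}$ is an immersion of $\cM/SO(3)$ into the distributions.

Suppose that $(V,\dot p)$ lies in the kernel of its differential. The singular part gives $\dot p=0$. Since $h'(e)>0$ for $e>0$, the regular part gives $\dot e=0$. Thus the pull-back of the round metric does not change to first order. Near a regular point of $u$, it follows that $V=b\times u$ for some $b\in\R^3$. Both sides are holomorphic, so this holds everywhere, as required.

On a compact subset of $\cM/SO(3)$, finitely many directions $\dot\varphi$ suffice for transversality. By Sard's theorem, the set of $\varphi$ for which all critical points in that subset are nondegenerate is open and dense. We intersect over a countable exhaustion and over the countably many choices of degree, orders and weights. Nondegenerate critical points are isolated in $\cM/SO(3)$, so the remaining assertions follow from (a) and (b). \qed

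\section{The round sphere}\label{s:round}

\begin{proof}[Proof of Corollary~\ref{c:round}]
If $u$ is not an isometry then, after composing with isometries, $u(z)=e^\tau z$ with $\tau>0$. Put $x_3=(1-|z|^2)/(1+|z|^2)$. Then $e(u)$ is a strictly increasing function of $x_3$. Its only critical points are the poles, where it equals $e^{\pm2\tau}$. By Theorem~\ref{t:main}(a), every $p_j$ is a pole.

Now differentiate $W$ with respect to $\tau$. The sum in \eqref{W} contributes an element of $8\pi\mathbb Z$. The dilation field has divergence $2x_3$, so the integral contributes
\[
2\int_{S^2}h(e(u))\,x_3\,dA .
\]
This is positive, because $h(e(u))$ increases with $x_3$. It is less than $2E(u)=8\pi$, because $0\leqslant h(e)\leqslant e$. So $dW\neq0$, which is a contradiction.
\end{proof}

Rotations, on the other hand, can carry many bubbles. Modulo rotations of the target, the maps of degree one near the identity form a family $u_a$, $a\in\R^3$, with $\log e(u_a)(x)=2a\cdot x+O(|a|^2)$. Hence
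\[
W(u_a,p)=\text{const}+8\pi\,a\cdot\sum_jd_jp_j+O(|a|^2).
\]
Take three weights that satisfy the strict triangle inequalities. The solutions of $\sum_jd_jp_j=0$ form one $SO(3)$-orbit, along which $p\mapsto\sum_jd_jp_j$ is a submersion. They are therefore nondegenerate critical points of index $3$. Theorem~\ref{t:main}(b) gives $\al$-harmonic maps of Morse index $3(d_1+d_2+d_3-1)$ that converge weakly to the identity and carry a tower of bubbles at each of the three points. Unlike the examples of \cite{LMM1,LMM2}, these maps are not rotationally symmetric.

\appendix
\section{A tree of bubbles for each pair $d\geqslant k$}

\begin{proposition}\label{p:models}
For all integers $d\geqslant k\geqslant1$ there is a tree of spaces of bubbles, with slices and essential sets as in Section~\ref{s:glue}, whose top bubble has order $k$ at $\infty$ and total weight $d$.
\end{proposition}

\begin{proof}
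We use induction on $d$. It suffices to find the top bubble, with marked points satisfying $d_j\geqslant k_j$. We write a holomorphic bubble as a rational function $w(z)$ in a target chart, and we omit additive constants.

The product $\prod_{w(z)=y}w'(z)$ is a polynomial $\beta\prod_i(y-v_i)$ in $y$. Its zeros are the finite critical values, counted with multiplicity, together with $w(\infty)$ if this is finite. Integrate over the target and use $\int\log|y-v|^2dA(y)=4\pi\log(1+|v|^2)$. This gives
\begin{equation}\label{entropy}
\frac1{4\pi}\int_\C e\log e\,dA=\log|\beta|^2+\sum_i\log(1+|v_i|^2).
\end{equation}
Below we write $F=W^\flat/4\pi$. With $\theta=R^2/(1+R^2)$, we shall also use
\begin{equation}\label{taylor}
\log\frac{1+R^2|1+\eta|^2}{1+R^2}=2\theta\re\eta+\theta(1-\theta)|\eta|^2-\theta^2\re\eta^2+O(|\eta|^3).
\end{equation}
The following six cases cover all pairs $(k,d)$.

\medskip\noindent\emph{Case 1: $d=k$.}
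Take the slice $w=z^k+c_{k-2}z^{k-2}+\dots+c_0$, with no marked points. Then $F=\sum_i\log(1+|v_i|^2)$. The scaling $w\mapsto s^kw(z/s)$ multiplies each $v_i$ by $s^k$. So $z^k$ is the only critical point, and it is a strict minimum.

\medskip\noindent\emph{Case 2: $d\geqslant2k$ and $2d\neq k(k+1)$.}
Take $w=z^k+c$, and mark $0$ with order $k$ and weight $d-k$. Then
\[
F=(k+1-2d/k)\log(1+|c|^2),
\]
and $c=0$ is nondegenerate. For $k=1$ its index is $2$.

\medskip\noindent\emph{Case 3: $2d=k(k+1)$ and $k\geqslant4$.}
Again take $w=z^k+c$. Mark $0$ with order $k$ and weight $d-k-2\geqslant k$. Mark also two points of order and weight $1$, with values $\eta\pm R$, where $R>0$. Then
\[
F=\frac4k\log(1+|c|^2)+\sum_\pm\Big(\frac{k-1}k\log|\eta\pm R-c|^2-2\log(1+|\eta\pm R|^2)\Big).
\]
There is a critical point at $c=\eta=0$, $\theta=\frac{k-1}{2k}$. It is nondegenerate in $R$, and the mixed derivatives in $R$ and $(c,\eta)$ vanish by symmetry. In $(c,\eta)$ the Hessian is a positive multiple of
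\[
\tfrac2{k+1}|c|^2-\re(\eta-c)^2-\tfrac{k+1}{2k}|\eta|^2+\tfrac{k-1}{2k}\re\eta^2 .
\]
On the real parts its determinant is $-1/k$, and on the imaginary parts it is $-1$.

\medskip\noindent\emph{Case 4: $d=k+m$ with $2\leqslant m\leqslant k-1$.}
Take
\[
w=R\Big(\frac{z^k+kz^{-1}}{k+1}+\sum_{l=1}^ky_lz^{l-1}\Big),\qquad R>0,
\]
and mark a point $p$ near $0$ with order $1$ and weight $m-1$. For small $y$, the function $\log e(p)$ has a nondegenerate maximum near $0$, with value $-\log R^2+2R^2|y_1|^2+o(|y|^2)$. The critical values are $R\z^{-1}(1+\eta_\z)$, where $\z^{k+1}=1$ and
\[
\eta_\z=\sum_ly_l\z^l-\frac1{2k}\Big(\sum_l(l-1)y_l\z^l\Big)^2+O(|y|^3).
\]
The coefficient $\beta$ is constant, and $A(w,\infty)$ is proportional to $R^{-2}$. Eliminating $p$, we get
\[
F=\sum_\z\log(1+R^2|1+\eta_\z|^2)-\frac{m(k+1)}k\log R^2+2(m-1)R^2|y_1|^2+o(|y|^2).
\]
There is a critical point at $y=0$, $\theta=m/k$. It is nondegenerate in $R$, with no mixed terms. By \eqref{taylor}, the Hessian in $y$ is a positive multiple of
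\[
(k-m)\sum_l|y_l|^2-\re\sum_l\big(m+(l-1)(k-l)\big)y_ly_{k+1-l}+\frac{2(m-1)k^2}{(k+1)(k-m)}|y_1|^2 .
\]
It splits into blocks $\{y_l,y_{k+1-l}\}$. For $2\leqslant l\leqslant k-1$ the block is nondegenerate, since $m+(l-1)(k-l)\geqslant k>k-m$. The block $\{y_1,y_k\}$ is nondegenerate because
\[
(k-m)^2+\frac{2(m-1)k^2}{k+1}-m^2=\frac{k\,(k^2-k-2m)}{k+1}>0 .
\]

\medskip\noindent\emph{Case 5: $d=k+1$ and $k\geqslant2$.}
Here the Hessian at the symmetric point is degenerate, and we argue globally. Take the slice
\[
w=z^k+c_{k-1}z^{k-1}+\dots+c_0+c/z,\qquad c>0,
\]
with no marked points. Then $F=\sum_{i=1}^{k+1}\log(1+|v_i|^2)-\log c^2$. It is invariant under $w\mapsto\z w(\z z)$ for $\z^{k+1}=1$. The fixed set is the ray $z^k+c/z$. On this ray $F$ has exactly one critical point, which is nondegenerate along the ray. Let $K$ be the set of all critical points of $F$ at the level of this one. Since $e^F$ is semialgebraic, it has finitely many critical values, so $K$ is isolated.

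We claim that $K$ is compact. Put $P=zw$. The critical points $b_i$ of $w$ are the zeros of $S=zP'-P$, and $v_i=P'(b_i)$. These formulas make sense for every monic $P$ of degree $k+1$. Suppose that all $v_i$ vanish. Then each $b_i$ is a multiple zero of $P$, and its order in $S$ is one less than its order in $P$, unless $b_i=0$, when the orders agree. Counting degrees gives $P=z^{k+1}$. By homogeneity, therefore, the coefficients of $a^{-k-1}P(az)$ are always bounded, where $a=\max_i|v_i|^{1/k}$.

At a critical point, differentiating along the scaling $w\mapsto s^kw(z/s)$ gives
\[
\sum_i\frac{|v_i|^2}{1+|v_i|^2}=\frac{k+1}k\leqslant\frac32 .
\]
So all the $v_i$ but one satisfy $|v_i|^2\leqslant3$. On $K$ it follows that $c$ is comparable to $1+a^k$. It remains to bound $a$.

Suppose that $a\to\infty$ along a sequence in $K$. Then $r:=\min_i|b_i|\leqslant c^{1/(k+1)}=o(a)$. The function $(r/c)(w(rz)-c_0)$ has derivative $-z^{-2}\prod_i(1-rz/b_i)$. So it subconverges to $1/z$ plus a nonconstant polynomial. The limit has two distinct poles, so it cannot be a covering branched over only two points. Hence it has two distinct finite critical values.

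Thus there are $b_i,b_j=O(r)$ for which $|v_i-v_j|$ is comparable to $c/r$, which tends to infinity. Only one critical value is unbounded, so $|v_i-v_j|$ is comparable to $a^k$. But
\[
|v_i-v_j|=|P'(b_i)-P'(b_j)|\leqslant Ca^{k-1}r=o(a^k).
\]
This contradiction proves the claim.

Finally, on an invariant isolating neighbourhood of $K$, approximate $F$ in $C^2$ by an invariant Morse function \cite{Wa}. A generator of the cyclic group fixes exactly one of its critical points and permutes the others. By the Hopf trace formula, its Lefschetz number on the cohomology of the Conley index is $\pm1$. So $K$ is essential.

\medskip\noindent\emph{Case 6: $(k,d)=(3,6)$.}
Take the slice
\[
w=R\,\frac{z^3+x_2z+x_3}{z^6+1+Y},\qquad Y=\sum_{l=1}^5y_lz^l,\qquad R>0,
\]
near $x=y=0$, with no marked points. If $r_1,\dots,r_6$ are the residues of $w$, then \eqref{entropy} gives
\[
F=\sum_{i=1}^8\log(1+|v_i|^2)-\sum_j\log|r_j|^2+2\log R^2 .
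\]
At $x=y=0$ this is $6\log(1+R^2/4)-4\log R^2$, which has a nondegenerate critical point at $R^2=8$. By symmetry this is a critical point of $F$, and there are no mixed terms in $R$ and $(x,y)$.

We expand to second order in $(x,y)$. Up to sign, $R^{-6}\prod_jr_j$ is the resultant of the numerator and denominator divided by the discriminant of the denominator. This gives
\[
\sum_j\log r_j=6\log R-2x_2y_2-3x_3y_3+3x_3^2+\frac1{12}\sum_ll(6-l)y_ly_{6-l}.
\]
The two critical values near $0$ contribute $2R^2|x_3|^2=16|x_3|^2$. The other six are $\pm\frac R2e^{s(\z)}$, where $\z^6=1$. With $X=x_2\z^{-2}+x_3\z^{-3}$ and $Y=Y(\z)$,
\[
s=X-\frac Y2-\frac{X^2}2+\frac{Y^2}8+\frac1{18}\Big(2x_2\z^{-2}+3x_3\z^{-3}+\frac12\sum_l(l-3)y_l\z^l\Big)^2 .
\]
Each of them contributes $\frac43\re s+\frac49(\re s)^2$. Put $q_3=y_3-2x_3$, $q_4=y_4-2x_2$, and $q_l=y_l$ otherwise. The quadratic part of $F$ is then
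\[
\frac13\sum_l|q_l|^2+16|x_3|^2+\re\Big(\frac19q_1q_5-\frac29q_2q_4+\frac43q_2x_2-\frac16q_3^2+4q_3x_3+4x_3^2\Big).
\]
The block $\{q_1,q_5\}$ is positive definite. The block $\{q_2,q_4,x_2\}$ is nondegenerate, since $x_2$ pairs only with $q_2$ and the form in $q_4$ is definite. The block $\{q_3,x_3\}$ has determinant $-2/3$ on the real parts and $2$ on the imaginary parts. So the critical point is nondegenerate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A. Ambrosetti and A. Malchiodi, \emph{Perturbation methods and semilinear elliptic problems on $\R^n$}, Progr. Math. 240, Birkh\"auser, 2006.

\bibitem{BR} C. Bayer and A. M. Roberts, \emph{Energy identity and no neck property for $\ep$-harmonic and $\al$-harmonic maps into homogeneous target manifolds}, Calc. Var. Partial Differential Equations 65 (2026), Paper No. 57.

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau vortices}, Birkh\"auser, 1994.

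\bibitem{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conf. Ser. in Math. 38, Amer. Math. Soc., 1978.

\bibitem{EL} J. Eells and L. Lemaire, \emph{A report on harmonic maps}, Bull. London Math. Soc. 10 (1978), 1--68.

\bibitem{GZ} R. Gao and M. Zhu, \emph{Spectral and convex geometry of $\al$-harmonic maps and sharp Morse index rigidity}, arXiv:2611.00642.

\bibitem{Gi} M. Gianocca, \emph{Rigidity in the Ginzburg--Landau approximation of harmonic spheres}, arXiv:2509.02389.

\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982), 23--86.

\bibitem{HLM} J. H\"orter, T. Lamm and M. Micallef, \emph{Rigidity of $\ep$-harmonic maps of low degree}, arXiv:2112.11836.

\bibitem{La} T. Lamm, \emph{Energy identity for approximations of harmonic maps from surfaces}, Trans. Amer. Math. Soc. 362 (2010), 4077--4097.

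\bibitem{LMM1} T. Lamm, A. Malchiodi and M. Micallef, \emph{Limits of $\al$-harmonic maps}, J. Differential Geom. 116 (2020), 321--348.

\bibitem{LMM2} T. Lamm, A. Malchiodi and M. Micallef, \emph{A gap theorem for $\al$-harmonic maps between two-spheres}, Anal. PDE 14 (2021), 881--889.

\bibitem{LZ} J. Li and X. Zhu, \emph{Energy identity and necklessness for a sequence of Sacks--Uhlenbeck maps to a sphere}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 103--118.

\bibitem{LW} Y. Li and Y. Wang, \emph{A weak energy identity and the length of necks for a sequence of Sacks--Uhlenbeck $\al$-harmonic maps}, Adv. Math. 225 (2010), 1134--1184.

\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981), 1--24.

\bibitem{Sh} B. Sharp, \emph{Low-energy $\al$-harmonic maps into the round sphere}, arXiv:2402.02875.

\bibitem{To} P. Topping, \emph{Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow}, Ann. of Math. 159 (2004), 465--534.

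\bibitem{Wa} A. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969), 127--150.

\end{thebibliography}

\end{document}
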